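\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
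\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}

\title{Rigidity properties of linear groups with semisimple\\ Zariski closure in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}

\subsection{Stationary measures on homogeneous spaces}

Let $\Lambda$ be a discrete subgroup of a locally compact group $G$, and let $\mu$ be a probability measure on $G$. A probability measure $\nu$ on $G/\Lambda$ is \emph{stationary} if $\mu*\nu=\nu$. It is \emph{homogeneous} if it is carried by one closed orbit of its stabilizer.

For real and $p$-adic groups, Benoist and Quint \cite{BQ2} proved that ergodic stationary measures are homogeneous when $\mu$ is compactly supported and generates a group whose Zariski closure is connected and semisimple, with no bounded factor. We study the same problem over local fields of positive characteristic.

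\subsection{The main results}

Let $k$ be a local field of characteristic $p\ge 2N-1$, let $G$ be any closed subgroup of $\GL_N(k)$, and let $\Lambda$ be any discrete subgroup of $G$. For finitely generated groups with Zariski closure as above, we prove that every ergodic stationary measure on $G/\Lambda$ is invariant, and is the average of finitely many homogeneous measures. The finite average cannot be avoided.

The acting group need not be Zariski dense in $G$, and nothing is assumed about the field generated by its traces. The proof uses no classification of measures invariant under unipotent groups.

\section{Introduction}

\subsection{Background}

In characteristic zero the subject is well developed. Tori were treated by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}. Benoist and Quint treated Zariski dense subgroups of simple groups in \cite{BQ1}, and groups with semisimple Zariski closure inside an arbitrary group in \cite{BQ2}. Their proofs end with Ratner's theorem. For extensions and effective versions see Eskin--Lindenstrauss \cite{EsL} and B\'enard--He \cite{BH}.

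In characteristic $p$ the closest earlier results are the following. Einsiedler and Ghosh \cite{EG} classified measures invariant under a semisimple algebraic group, for large $p$. Mohammadi and Salehi Golsefidy \cite{MS} removed the restriction on $p$. Einsiedler, Lindenstrauss and Mohammadi \cite{ELM} treated positive entropy measures and joinings for diagonal groups of higher rank. None of these theorems applies to a discrete free group, even for invariant measures.

The obstacle, explained in \cite[\S1.3]{ELM}, is that dynamical arguments produce invariance under a closed subgroup of a unipotent group which depends on the point. In characteristic $p$ such a subgroup need not be a vector space over any infinite subfield, and $k$ has uncountably many closed subfields.

Subfields are also the obstacle that Dinai \cite{D} overcame in extending Helfgott's growth theorem \cite{H} from $\SL_2(\F_p)$ to $\SL_2(\F_q)$. There one twists a commuting set by a generic matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. If there is no growth, a subfield appears, and it must contain the products $ad$. A generation theorem for traces then ties the subfield to the group.

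We use an analogue of this last step, though none of the theorems of \cite{D}. With $P=\operatorname{diag}(1,0)$, the number $1/ad$ is the value at $(a_1,a_2)=(g^{-1},g)$ of the \emph{cross-ratio}
\[
(Pa_1P)^{-1}(Pa_1a_2P)(Pa_2P)^{-1}.
\]
We show that the conditional measures of an invariant measure are preserved by cross-ratios. We also show that cross-ratios generate a semisimple ring, over which a subgroup of finite index of the acting group is defined. Together these two facts leave only finitely many possibilities for the subgroup which depended on the point.

\subsection{Main results}

\begin{defn}
A finitely generated group $\Gamma\le\GL_N(k)$ is \emph{admissible} if its Zariski closure $\bH$ is connected, semisimple and non-trivial, and $\Gamma$ is unbounded in every non-trivial algebraic representation of $\bH$ over a finite extension of $k$. Equivalently, the last condition says that $\Gamma$ is unbounded in each simple factor of $\bH$.

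A probability measure $\mu$ on $\Gamma$ is \emph{admissible} if its support generates $\Gamma$ as a group and $\sum_g\mu(g)\log(\|g\|\|g^{-1}\|)<\infty$.
\end{defn}

\begin{thm}[See Theorem \ref{main} in \S\ref{conclusions}]\label{intro-main}
Let $k$ be a local field of characteristic $p\ge2N-1$. Let $G\le\GL_N(k)$ be closed, let $\Lambda\le G$ be discrete, and let $\Gamma\le G$ and $\mu$ be admissible. Then every ergodic $\mu$-stationary probability measure on $G/\Lambda$ is $\Gamma$-invariant, and is the average of a finite $\Gamma$-orbit of homogeneous measures.
\end{thm}

In particular the theorem classifies the ergodic $\Gamma$-invariant probability measures. It applies to joinings, by taking block diagonal matrices. It also applies to actions on tori, which need not be irreducible.

\begin{coro}[See Corollary \ref{tori} in \S\ref{conclusions}]\label{intro-tori}
Let $q$ be a power of $p\ge2d+1$, and let $\Gamma\le\SL_d(\F_q[t^{-1}])$ and $\mu$ be admissible. Then every ergodic $\mu$-stationary probability measure on $\big(\F_q((t))/\F_q[t^{-1}]\big)^d$ is a finite average of Haar measures on cosets of closed subgroups.
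\end{coro}

\begin{rem}
The finite average is necessary. Take $p\ge11$ with $p\equiv3\pmod 4$, $q=p^2$ and $d=4$. Let $\Gamma$ be generated by $\SL_4(\F_p[t^{-1}])$ and the scalar $i=\sqrt{-1}$, so that $\bH=\SL_4$. Let $Y$ be the subtorus with coefficients in $\F_p$. The average of the Haar measures of $Y$ and $iY$ is ergodic. No non-zero translation preserves it, so it is not homogeneous.
\end{rem}

We do not treat small characteristic or orbit closures; see \S\ref{questions}.

\subsection{Organization of the manuscript}

Section \ref{prelim} fixes notation. In \S\ref{tools} we recall leafwise measures and prove that stationary measures are invariant. Section \ref{algebra} is algebraic and ends with the generation theorem for cross-ratios. In \S\ref{leaves} we determine the leafwise measures, and in \S\ref{mainsec} we deduce the main results. Section \ref{questions} lists what remains open.

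\section{Preliminaries}\label{prelim}

\subsection{Notations}

Let $t$ be a uniformizer of $k$. All norms are ultrametric. A \emph{lattice} in a $k$-vector space is a compact open submodule over the ring of integers of $k$. We write $V=\mathrm M_N(k)$, and let $\GL_N(k)$ act on this algebra by $g(v)=gvg^{-1}$. In a product of linear maps of $V$, a group element always stands for this map. Put
\[
\Log(1+v)=\sum_{0<n<N}\frac{(-1)^{n-1}v^n}{n},\qquad \Exp v=\sum_{0\le n<N}\frac{v^n}{n!}.
\]

\subsection{Consequences of large characteristic}

The hypothesis on $p$ enters only through the next two results.

\begin{thm}[Jantzen \cite{J}, Serre \cite{S}]\label{JS}
In characteristic $p$, a representation of a connected reductive group of dimension at most $p$ is semisimple. If $W,W'$ are semisimple representations of a group and $\dim W+\dim W'-2<p$, then $W\otimes W'$ is semisimple.
\end{thm}

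\begin{thm}[Lazard \cite{L}]\label{lazard}
Let $\mathfrak n$ be an associative $\F_p$-algebra with $\mathfrak n^N=0$, where $N\le p$. Then $\Log$ and $\Exp$ are inverse bijections between the group $1+\mathfrak n$ and $\mathfrak n$. The logarithm of a subgroup is an additive subgroup.
\end{thm}

In proving Theorem \ref{intro-main} we may replace $G$ by $\GL_N(k')$ for a finite extension $k'$ of $k$. Indeed $G/\Lambda$ is closed in $\GL_N(k')/\Lambda$, and a group which has an orbit inside $G/\Lambda$ is contained in $G$. So from now on $X=\GL_N(k)/\Lambda$, and by Theorem \ref{JS} we may assume
\[
V=V_0\oplus V',\qquad V'=\bigoplus_{i\ge1}V_i .
\]
Here $V_0$ is the centralizer of $\Gamma$, and the $V_i$, $i\ge1$, are absolutely irreducible and non-trivial. On each of them $\Gamma$ is unbounded and has determinant $1$.

Let $\cA$ be the $k$-span of $\Gamma$ in $\End(V')$. It is the product of the algebras $\End(V_i)$, one for each isomorphism class. Let $\cZ$ be its centre. We write $v_i$ and $e_i$ for the components of $v\in V$ and $e\in\cA$. Call $e$ \emph{full} if $e_i\ne0$ for all $i\ge1$. Irreducibility of the $V_i$ and connectedness of $\bH$ give the following.

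\begin{fact}\label{generic}
If $e,e'\in\cA$ are full, then $eae'$ is full for all $a$ in a non-empty Zariski open subset of $\Gamma$.
\end{fact}

\section{Tools from Ergodic theory}\label{tools}

\subsection{The fundamental tools}

Let $U$ be a second countable, locally compact, totally disconnected group. Let $\mathcal M(U)$ be the space of Radon measures on $U$ whose support contains $1$, taken up to scalars. We normalize them on a fixed compact open subgroup, and fix a metric for the vague topology. The group $\Aut(U)$ acts continuously on $\mathcal M(U)$.

\begin{fact}[Leafwise measures; {\cite[\S4]{BQ1}, \cite[\S6]{EL}}]\label{leafwise}
Let $U$ act measurably, with discrete stabilizers, on a standard probability space $(\Omega,\lambda)$. The conditional measures of $\lambda$ along the orbits are described by a measurable map $\tau:\Omega\to\mathcal M(U)$, unique almost everywhere, with the following properties.
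\begin{enumerate}
\item[(a)] There is a conull set such that $\tau(uz)u=\tau(z)$ whenever $z$ and $uz$ lie in it. In particular $u$ is then in the support of $\tau(z)$.
\item[(b)] The map $\tau$ is unchanged when $\lambda$ is conditioned on a $U$-invariant function. An isomorphism of probability spaces which intertwines two actions through $\theta\in\Aut(U)$ carries $\tau$ to $\theta\tau$.
\item[(c)] If almost every $\tau(z)$ is represented by a measure invariant under left translation by $u$, then $\lambda$ is $u$-invariant.
\end{enumerate}
\end{fact}

\begin{thm}[Kakutani \cite{K}]\label{kakutani}
Let $F$ be a finite set of automorphisms of a probability space $\Omega$, and give $F^{\mathbb N}$ the uniform Bernoulli measure. A measurable function on $F^{\mathbb N}\times\Omega$ which is invariant under $(b_1b_2\dots,x)\mapsto(b_2b_3\dots,b_1^{-1}x)$ is almost everywhere an $F$-invariant function of $x$.
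\end{thm}

\subsection{From stationary measures to invariant measures}

We show that the Furstenberg entropy vanishes. Submodular inequalities for subspaces of a representation play a related part in \cite{BH}.

\begin{prop}\label{stiff}
Every $\mu$-stationary probability measure $\nu$ on $X$ is $\Gamma$-invariant.
\end{prop}

\begin{proof}
In this proof only, split $V_0$ into lines and number all the irreducible summands $V_1,V_2,\dots$. Call a subspace or a lattice \emph{split} if it is the sum of its intersections with them. Fix a split lattice $L_0$, and put $|g|=1+\log(\|g\|\|g^{-1}\|)$.

\emph{Step 1: a function on lattices.} For a compact open subgroup $K$ put $I_K(x)=-\log\nu(Kx)$. If $K'\le K$, then $\int(I_{K'}-I_K)\,d\nu$ is a conditional entropy, and lies between $0$ and $\log[K:K']$. For a lattice $L$ and large $n$, the set $1+t^nL$ is a group. Fix a shift invariant Banach limit and put
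\[
\Phi(L)=\operatorname*{LIM}_n\int(I_{1+t^nL}-I_{1+t^nL_0})\,d\nu .
\]
Then $0\le\Phi(L')-\Phi(L)\le\log[L:L']$ for $L'\subseteq L$. Shift invariance gives $\Phi(tL)=\Phi(L)+\delta$, with $\delta$ independent of $L$. Moreover
\begin{equation}\label{submod}
\Phi(L\cap L')+\Phi(L+L')\le\Phi(L)+\Phi(L').
\end{equation}
Indeed, on a free orbit of $1+t^n(L+L')$ this is subadditivity of entropy, and the total measure of the other orbits tends to $0$.

Let $h=\sum_g\mu(g)\int\log\frac{d(g\nu)}{d\nu}\,d(g\nu)\ge0$. We must show that $h=0$. For $K=1+t^nL$ we have
\[
I_K(gx)-I_K(x)=\log\frac{(g\nu)(Kgx)}{\nu(Kgx)}+\big(I_{g^{-1}Kg}(x)-I_K(x)\big).
\]
The first term on the right has $\mu\otimes\nu$-integrable negative part, and its integral increases to $h$ with $n$. The second has $L^1(\nu)$ norm $O_L(|g|)$, uniformly in $n$. The two terms on the left have the same law, so truncating them shows that the left side has integral $0$. Thus $h$ is finite and
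\begin{equation}\label{harm}
\Phi(L)-\sum_g\mu(g)\Phi(g^{-1}(L))=h\qquad\text{for every lattice }L.
\end{equation}

\emph{Step 2: a function on subspaces.} For a subspace $W$ put
\[
\Psi_m(W)=\Phi(L_0)-\Phi\big(L_0+t^{-m}(L_0\cap W)\big).
\]
Let $M\subseteq t^{-a}L_0$ be a lattice with $M\cap W=t^{-a}(L_0\cap W)$, and let $M'=M+t^{-a-m}(L_0\cap W)$. Then $M'\cap t^{-a}L_0=M$, so \eqref{submod} gives
\begin{equation}\label{tube}
\Phi(M)-\Phi(M')\le\Psi_m(W).
\end{equation}
In particular $\Psi_m(W)$ is subadditive in $m$. It is also locally constant in $W$. Hence $\psi=\lim\Psi_m/m=\inf\Psi_m/m$ is upper semicontinuous, and $\psi(V)=\delta$. The lattices defining $\Psi_m$ respect sums and intersections of subspaces, and the action of $g$, up to an index bounded independently of $m$. So \eqref{submod} and \eqref{harm} give
\[
\psi(W)+\psi(W')\le\psi(W+W')+\psi(W\cap W'),\qquad \psi(W)=\sum_g\mu(g)\psi(g^{-1}(W)).
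\]

Put $V_{<i}=\bigoplus_{l<i}V_l$ and $\alpha_i=(\psi(V_{<i}+V_i)-\psi(V_{<i}))/\dim V_i$. On subspaces $W\subseteq V_i$ consider the function $\psi(V_{<i}+W)-\psi(V_{<i})-\alpha_i\dim W$. It attains its maximum. The maximizers are closed under sums, and under $g^{-1}$ for $g$ in the support of $\mu$. So the largest maximizer is $\Gamma$-invariant. It is therefore $0$ or $V_i$, and the maximum is $0$.

Adding the components of a split subspace $W$ one at a time, we get
\[
\psi(W)\le\alpha(W):=\sum_i\alpha_i\dim(W\cap V_i).
\]
The split subspaces form a compact set on which $\alpha$ is locally constant. By subadditivity, for each $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{uniform}
\Psi_m(W)\le m(\alpha(W)+\eps)+C_\eps\qquad\text{for all $m$ and all split }W.
\end{equation}

\emph{Step 3.} Let $g\in\Gamma$. Choose $r=O(|g|)$ with $L=t^{-r}g^{-1}(L_0)\supseteq L_0$. There is a basis $(e_s)$ of $L_0$, each vector lying in some $V_i$, such that $(t^{-m_s}e_s)$ is a basis of $L$ and $m_1\ge\dots\ge m_{N^2}\ge m_{N^2+1}:=0$. Let $W_s$ be the span of $e_1,\dots,e_s$. Apply \eqref{tube} for $s=N^2,\dots,1$, and then \eqref{uniform}:
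\[
\Phi(L_0)-\Phi(L)\le\sum_s\Psi_{m_s-m_{s+1}}(W_s)\le r\sum_i\alpha_i\dim V_i+\eps m_1+N^2C_\eps .
\]
Here we used that $g$ has determinant $1$ on each $V_i$. Since $\sum\alpha_i\dim V_i=\delta$, this says that $\Phi(L_0)-\Phi(g^{-1}(L_0))\le O(\eps|g|)+N^2C_\eps$. Average over $\mu^{*n}$ and use \eqref{harm}. We get $nh\le O(\eps n)+N^2C_\eps$ for all $n$ and $\eps$, so $h=0$.
\end{proof}

\section{Useful properties of admissible groups}\label{algebra}

\subsection{A projection of minimal rank}

The group $\Gamma$ need not contain proximal elements. We use the usual substitute (cf.\ the proximal dimension in \cite{BQbook}).

Let $\cG$ be the set of full elements in the closure of $\cZ^\times\Gamma$ in $\cA$. For $\gamma\in\Gamma$, let $P_\gamma$ project each $V_i$, $i\ge1$, onto the sum of the generalized eigenspaces of $\gamma$ of largest modulus, along the other ones. This projection is a limit of powers of $\gamma$ rescaled by $\cZ^\times$, so $P_\gamma\in\cG$.

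\begin{lem}\label{minrank}
There is $\gamma\in\Gamma$ such that $P=P_\gamma$, $\fu=PV'$ and $\fu_i=PV_i$ satisfy the following.
\begin{enumerate}
\item[(a)] We have $\rank P_i\le\rank e_i$ for all $e\in\cG$ and $i\ge1$. The spectral radius of $\gamma$ on each $V_i$, $i\ge1$, exceeds $1$.
\item[(b)] There are norms on the $\fu_i$ for which every full element $PaP$, $a\in\Gamma$, is a similarity of each $\fu_i$.
\item[(c)] There are $a_1,a_2\in\Gamma$ such that $Pa_1P$, $Pa_2P$, $Pa_1a_2P$ are full and
\[
c_0=(Pa_1P)^{-1}(Pa_1a_2P)(Pa_2P)^{-1}
\]
has ratio greater than $1$ on each $\fu_i$. Here and below such inverses are taken on $\fu$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $e\in\cG$ of minimal rank. Applying Fact \ref{generic} to $eae'$ shows that $\rank e_i\le\rank e'_i$ for all $e'\in\cG$ and all $i$. Choose $a$ with $eae$ full. Then $(ea)^2$ and $ea$ have the same rank, so no component of $ea$ is nilpotent. Let $\gamma$ be close to $ea$ after rescaling. It has at most $\rank e_i$ eigenvalues of largest modulus on $V_i$, so $P$ also has minimal rank. Since $\Gamma$ is unbounded in $\SL(V_i)$, some element of $\cG$ is singular on $V_i$. Thus $P_i\neq1$, and (a) follows.

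By (a), the elements $e=PeP$ of $\cG$ are invertible on $\fu$. Their image in $\prod\PGL(\fu_i)$ is a compact semigroup, hence a compact group. This gives (b).

Let $e'\in\cG$ be a limit of rescaled powers $\gamma^{-r}$, $r\to\infty$. Choose $h,a_2\in\Gamma$ with $PhP$, $Pa_2P$ and $Phe'a_2P$ full, and put $a_1=h\gamma^{-r}$. Along our sequence $Pa_1P\to0$, while the components of $Pa_1a_2P$ stay away from $0$. This gives (c).
\end{proof}

We fix these choices, and extend $P$ by $0$ on $V_0$.

\begin{lem}\label{subalgebra}
The space $\fu$ is a subalgebra of $V$, and $\fu^N=0$. For every $h\in\Gamma$ the map $PhP$ is multiplicative on $\fu$.
\end{lem}

\begin{proof}
Grade $k^N$ and $V$ by the logarithm of the modulus of the eigenvalues of $\gamma$. Let $s_i>0$ be the top degree of $V_i$. Elements of $\fu$ raise the degree in $k^N$, so $\fu^N=0$. The span of $V_iV_j$ is a submodule with degrees at most $s_i+s_j$. Hence $\fu_i\fu_j\subseteq\bigoplus_{s_l=s_i+s_j}\fu_l$. So for $v\in\fu_i$ and $w\in\fu_j$, the vector $Ph(vw)$ is the part of degree $s_i+s_j$ of $h(v)h(w)$. That part is $Ph(v)\cdot Ph(w)$.
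\end{proof}

\begin{lem}\label{span}
The conjugates $hPh^{-1}$, $h\in\Gamma$, generate the $k$-algebra $\cA$. An endomorphism of $V_i$ which preserves every $h(\fu_i)$ is a scalar.
\end{lem}

\begin{proof}
We may extend scalars. Let $\mathcal B\subseteq\End(V_i)$ be a unital subalgebra normalized by $\bH$. Its radical maps $V_i$ to a proper submodule, so the radical is zero. Since $\bH$ is connected, $V_i$ is isotypic for $\mathcal B$. Thus $V_i=W_1\otimes W_2$, with $\mathcal B=\End(W_1)$, and $\bH$ acts projectively and irreducibly on both factors. Accordingly $P_i=P^{(1)}\otimes P^{(2)}$.

If $\dim W_s>1$, then $\Gamma$ is unbounded in $\PGL(W_s)$. So some $e\in\cG$ has a singular factor on $W_s$. Lemma \ref{minrank}(a), applied to a full element $Pae$, shows that $P^{(s)}\neq1$. Consequently, if $\mathcal B$ preserves $\fu_i$ then $\dim W_1=1$, and if $\mathcal B$ contains $P_i$ then $\dim W_2=1$.

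The first conclusion proves the second assertion. The second conclusion shows that the algebra generated by the conjugates of $P$ maps onto a non-zero ideal of each $\End(V_i)$, hence onto $\End(V_i)$. If this algebra were smaller than $\cA$, it would identify $\End(V_i)$ and $\End(V_j)$ equivariantly, for two non-isomorphic summands. This is impossible because $\bH$ has no characters.
\end{proof}

\subsection{Contracting words}

Norm $V$ by the maximum over the summands $V_0$, $\fu_i$ and $(1-P)V_i$, using the norms of Lemma \ref{minrank}(b) on the $\fu_i$. Rescale so that $\|vw\|\le\|v\|\|w\|$.

Every element of $\Gamma$ is a product of two elements $a$ with $PaP$ full. So there is a finite generating set $A\supseteq\{1,\gamma,a_1,a_2,a_1a_2\}$ consisting of such elements. Put
\[
F=\gamma^mA\gamma^m .
\]
This set contains $\gamma^{2m}$ and $\gamma^{2m+1}$, so it generates $\Gamma$. For $f\in F$ let $\rho_i(f)$ be the ratio of $PfP$ on $\fu_i$. Fix $m$ so large that
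\begin{equation}\label{letter}
\rho_i(f)>1,\qquad\|(f-PfP)|_{V_i}\|\le\tfrac12\rho_i(f)\qquad(f\in F,\ i\ge1).
\end{equation}
Let $F^*$ be the set of finite words in $F$, which we also regard as elements of $\Gamma$. It is Zariski dense in $\bH$, because a Zariski closed subsemigroup of $\bH$ is a group. Extend $\rho_i$ multiplicatively to words, and put $\rho_0=1$. Let $B=F^{\mathbb N}$, with the uniform Bernoulli measure $\beta$.

\begin{lem}\label{words}
Let $g\in F^*$ have length $n$, and let $i\ge1$.
\begin{enumerate}
\item[(a)] The norm and the spectral radius of $g$ on $V_i$ equal $\rho_i(g)$. The map $PgP$ is a similarity of $\fu_i$ with this ratio. In particular $Q_g=(PgP)^{-1}Pg$ has norm $1$.
\item[(b)] Put $\iota_g=g(PgP)^{-1}:\fu\to V'$. For $b\in B$ the limit $\iota_b=\lim\iota_{b_1\cdots b_n}$ exists and is continuous in $b$. It is an isometric embedding of algebras, and $P\iota_b=1$. Write $\fu_b=\iota_b\fu$.
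\item[(c)] We have $g\iota_b=\iota_{gb}\,\theta(g,b)$, where $\theta(g,b)=Pg\iota_b$ is an automorphism of the algebra $\fu$ and a similarity of ratio $\rho_i(g)$ on $\fu_i$. For $v\in V_i$,
\begin{equation}\label{align}
\dist(g(v),\fu_{gb})\le2^{-n}\rho_i(g)\|v\|.
\end{equation}
\item[(d)] There are words $h_1,\dots,h_s$ with the following property. If $Q_l$ lies in the closure of $\{Q_{g'h_l}:g'\in F^*\}$ for each $l$, then $Q_1,\dots,Q_s$ have no common kernel in $V'$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $v\in V_i$ \emph{aligned} if $\|Pv\|=\|v\|\ne0$. By \eqref{letter}, if $\|Pv\|>\frac12\|v\|$ then $f(v)$ is aligned and has norm $\rho_i(f)\|Pv\|$. Otherwise $\|f(v)\|\le\frac12\rho_i(f)\|v\|$. This proves (a). It also proves that
\begin{equation}\label{kernel}
Pg(v)=0\quad\Longrightarrow\quad\|g(v)\|\le2^{-n}\rho_i(g)\|v\|,
\end{equation}
since then the second case occurs at every letter.

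Let $w\in\fu_i$ and $g'\in F^*$. The vector $\iota_{gg'}w-\iota_gw$ is killed by $P$, and equals $g(v)$ with $\|v\|\le\|w\|/\rho_i(g)$. So its norm is at most $2^{-n}\|w\|$. With Lemma \ref{subalgebra} this gives (b). The identity in (c) holds for finite words in place of $b$, and passes to the limit. For \eqref{align}, apply \eqref{kernel} to $v-\iota_b\theta(g,b)^{-1}Pg(v)$.

For (d), let $0\ne v\in V'$. By Zariski density there are $i$ and a word $h$ with $Ph(v_i)\ne0$. After prefixing enough letters $\gamma^{2m}$ we may assume that $h(v_i)$ is aligned. Then $\|Q_{g'h}v_i\|=\|h(v_i)\|/\rho_i(h)$ for every $g'$. Being aligned is an open condition and the projective space of $V'$ is compact, so finitely many words $h$ suffice.
\end{proof}

Multiplication by an element of $V_0$, on either side, commutes with $\cA$. Since $\iota_bP\in\cA$, it preserves each $\fu_b$.

\subsection{Generation by cross-ratios}

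We cut words in the middle of a letter. Put
\[
\cW=\{g\gamma^ma_1^e:\ g\in F^*,\ e=0,1\},\qquad
\cJ=\{a_2^e\gamma^m\iota_b:\ b\in B,\ e=0,1\}.
\]
For $\omega\in\cW$ and $j\in\cJ$ we have $\omega j=h\iota_b$ for some $h\in F^*$. So $P\omega j$ is invertible. The elements $\omega_0=\gamma^m$ and $j_0=\gamma^m|_\fu$ belong to $\cW$ and $\cJ$, hence $Pj$ and $P\omega P$ are invertible too.

\begin{defn}
For $\omega\in\cW$ and $j\in\cJ$, define a projection and a cross-ratio by
\[
\Pi(j,\omega)=j(P\omega j)^{-1}P\omega\in\cA,\qquad c(\omega,j)=(P\omega P)^{-1}(P\omega j)(Pj)^{-1}.
\]
Let $R\subseteq\cA$ be the closed subring generated by the $\Pi(j,\omega)$. No scalars are adjoined. It contains $P=\Pi(j_0,\omega_0)$. Put $E=PRP$.
\end{defn}

The next proposition takes the place of the trace generation theorem of \cite{D}. For fields of definition of Zariski dense subgroups see also Pink \cite{P}.

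\begin{prop}\label{ring}
\begin{enumerate}
\item[(a)] The closed ring generated by the $c(\omega,j)^{\pm1}$ is $E$, and $c_0$ is one of the $c(\omega,j)$.
\item[(b)] The rings $E$ and $R$ are semisimple Artinian, and $R$ contains the identity of $V'$.
\item[(c)] We have $\Gamma\subseteq\cZ^\times R^\times$. The resulting homomorphism $z:\Gamma\to\cZ^\times/(\cZ^\times\cap R^\times)$ has finite image.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $c(\omega,j)=\Pi(j_0,\omega)\Pi(j,\omega_0)$ and $c(\omega,j)^{-1}=P\Pi(j,\omega)P$. Conversely,
\[
P\,\Pi(j_1,\omega_1)\cdots\Pi(j_r,\omega_r)\,P=c(\omega_1,j_1)^{-1}c(\omega_1,j_2)\,c(\omega_2,j_2)^{-1}\cdots c(\omega_r,j_r)^{-1}.
\]
Finally $c_0=c(\gamma^ma_1,a_2j_0)$.

(b) The rational map $(h,h')\mapsto h(Ph'hP)^{-1}Ph'$ takes values in $R$ on the Zariski dense subset $\gamma^mF^*\times F^*\gamma^m$ of $\bH\times\bH$. So wherever it is defined, its value is in the span $kR$. Taking $h'=h^{-1}$ and using Lemma \ref{span}, we get $kR=\cA$ and $kE=P\cA P$. A nilpotent ideal of $R$ or $E$ spans a nilpotent ideal of one of these semisimple algebras. Hence $R$ and $E$ are semiprime.

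The closed ring $E$ contains $c_0^{\pm1}$, and $c_0^{-1}$ is a strict contraction. So $E$ contains the local field $\F_p((c_0^{-1}))$. Being locally compact, $E$ has finite dimension as a left vector space over this field. Thus $E$ is Artinian, and therefore semisimple.

It follows that $P$ is a sum of idempotents $e$ for which $eRe$ is a division ring. In a semiprime ring each such $Re$ is a minimal left ideal, so $P$ lies in the socle of $R$. Also, in a semiprime ring every finite sum of minimal left ideals is generated by an idempotent. Choose such an idempotent $e$ of maximal rank on $V'$. Then the socle is $Re$. The socle is a two-sided ideal, so $\cA e\supseteq\cA P\cA=\cA$. Hence $e=1$, and $R$ is semisimple.

(c) Write $R=\prod R_s$, where $R_s$ is simple with centre $l_s\subseteq\cZ$. Exactly one factor $R_s$ acts non-trivially on a given $V_i$. Its centre acts through an embedding $l_s\to k$. The map $R_s\otimes_{l_s}k\to\End(V_i)$ is onto and its source is simple, so it is an isomorphism. In particular $R_s$ has degree $\dim V_i$ over $l_s$.

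Let $f\in F$ and $f'=\gamma^mf\gamma^{-m}$. The projection $\Pi_b=\Pi(\gamma^m\iota_b,\omega_0)\in R$ has image $\gamma^m(\fu_b)$, and $f'$ maps this space onto the image of $\Pi_{fb}$. Consider the $l_s$-linear equations
\[
(1-\Pi_{fb})\,r\,\Pi_b=0\qquad(b\in B)
\]
in the unknown $r\in R_s$. By Lemma \ref{span} and Zariski density, their solutions in $\End(V_i)$ are exactly the multiples of $f'$. So there is a non-zero solution in $R_s$. On every $V_i$ belonging to $R_s$ it is a non-zero multiple of $f'$. Hence $f'\in\cZ^\times R^\times$. These elements $f'$ generate $\Gamma$.

Write $g\in\Gamma$ as $\zeta r$, with $\zeta\in\cZ^\times$ and $r\in R^\times$. Let $d_s$ be the degree of $R_s$. Since $g$ has determinant $1$ on each $V_i$, on the summands belonging to $R_s$ the element $\zeta^{-d_s}$ is the reduced norm of $r_s$. So $z(\Gamma)$ is abelian of finite exponent. It is finitely generated, hence finite.
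\end{proof}

\begin{coro}\label{inR}
The group $\Gamma$ normalizes $R$, and $[\Gamma,\Gamma]\subseteq R^\times$. For $g\in F^*$ and $b\in B$ we have
\[
Q_g\in R,\qquad\iota_bP\in R,\qquad\theta(g,b)\in z(g)E^\times .
\]
There are finitely many $b^l\in B$ and $r_l\in R$ with $1=\sum_l\iota_{b^l}Pr_l$.
\end{coro}

\begin{proof}
The first sentence follows from Proposition \ref{ring}(c). Write $g=\zeta r$. An element of the Artinian ring $E$ which is invertible on $\fu$ is invertible in $E$. The scalar $\zeta$ cancels in $Q_g$ and $\iota_gP$, and $R$ is closed. This gives the three memberships. The right ideal generated by the $\iota_bP$ is $eR$ for an idempotent $e$. The spaces $\fu_b$ span $V'$, so $e=1$.
\end{proof}

\section{Invariance properties of leafwise measures}\label{leaves}

From now on $\nu$ is an ergodic $\Gamma$-invariant probability measure on $X$. The group $U=1+\fu$ acts on $B\times X$ by $(1+w)(b,x)=(b,(1+\iota_bw)x)$, with discrete stabilizers. Let $\tau(b,x)$ be the leafwise measures of $\beta\otimes\nu$. Automorphisms of the algebra $\fu$ act on $U$. By Lemma \ref{words}(c) and Fact \ref{leafwise}(b), almost everywhere
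\begin{equation}\label{equiv}
\tau(gb,gx)=\theta(g,b)\,\tau(b,x)\qquad(g\in F^*).
\end{equation}

\subsection{Invariance under cross-ratios}

\begin{prop}\label{cross}
For almost every $b$ there is an invertible $M\in P\cA P$ normalizing $E$ such that each $Mc(\omega,j)M^{-1}$ is an automorphism of the algebra $\fu$ which fixes $\tau(b,x)$ for $\nu$-almost every $x$.
\end{prop}

\begin{proof}
Let $\Delta_b$ be the group of automorphisms of the algebra $\fu$ which fix $\tau(b,x)$ for almost every $x$. It is closed.

Choose $b,b^1,b^2,\dots$ and $x$ independently, with laws $\beta$ and $\nu$, and put $g_n=b_1\cdots b_n$. Fix a word $h$ and an index $l$. The law of $(g_nhb^l,x)$ is at most a constant times $\beta\otimes\nu$, uniformly in $n$. This point tends to $(b,x)$. By Lusin's theorem,
\begin{equation}\label{lusin}
\tau(g_nhb^l,x)\to\tau(b,x)
\end{equation}
in probability. Along a subsequence of $n$ the convergence is almost sure for all $h$ and $l$. So for almost every $b$ we can fix a dense sequence $(b^l)$ in $B$ such that, for almost every $x$, both \eqref{lusin} along this subsequence and \eqref{equiv} at the points $(b^l,x)$ hold. From here on only $x$ is random.

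For $j=a_2^e\gamma^m\iota_{b^l}$ and $\omega\in\cW$ put
\[
\tau_j(x)=\tau\big(b^l,(a_2^e\gamma^m)^{-1}x\big),\qquad M_n(\omega,j)=Pg_n\omega j .
\]
Write $\approx$ when the distance between two expressions tends to $0$ in $\nu$-measure. Apply \eqref{equiv} and \eqref{lusin} to the word $h=\omega a_2^e\gamma^m$. Since $\nu$ is invariant under $g_n\omega$, we get
\[
\tau(b,g_n\omega x)\approx M_n(\omega,j)\,\tau_j(x).
\]
By Lemma \ref{words}(c), the automorphism $M_n(\omega,j)M_n(\omega',j)^{-1}$ is a similarity of each $\fu_i$, with a ratio independent of $n$. So these automorphisms stay in a compact set. The law of $\tau(b,g_n\omega'x)$ is also independent of $n$. Therefore we may apply them to both sides of $\approx$, and we obtain
\[
\tau(b,g_n\omega x)\approx M_n(\omega,j)M_n(\omega',j)^{-1}\,\tau(b,g_n\omega'x).
\]
Go from $\omega_0$ to $\omega$ using $j$, and come back using another element $j'$ of the same form. After substituting $x$ for $g_n\omega_0x$ this gives
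\[
\tau(b,x)\approx M_n(\omega_0,j')M_n(\omega,j')^{-1}M_n(\omega,j)M_n(\omega_0,j)^{-1}\,\tau(b,x).
\]

Choose $D_n\in\cZ^\times$ whose modulus on each $V_i$ is $\rho_i(g_n)$ up to a bounded factor. Passing to a subsequence, assume $D_n^{-1}Pg_n\to\alpha$. Then $\alpha P$ and all the maps $\alpha\omega j$ are invertible on $\fu$, and
\[
(\alpha\omega_0j')(\alpha\omega j')^{-1}(\alpha\omega j)(\alpha\omega_0j)^{-1}\in\Delta_b .
\]
By continuity this holds for all $j,j'\in\cJ$. Take $j'=j_0$, and put $M=\alpha\omega_0P$ and $q_\omega=(\alpha\omega P)^{-1}\alpha\omega$. We find that $M^{-1}\Delta_bM$ contains $(q_\omega j)(q_{\omega_0}j)^{-1}$. Hence it contains $(q_\omega j)(q_{\omega'}j)^{-1}$ for all $\omega,\omega'\in\cW$.

Apply this to the pair $\gamma^{2mr}\omega$, $\gamma^{2mr}\omega_0$ and let $r\to\infty$. Since $(\alpha\gamma^{2mr}P)^{-1}\alpha\gamma^{2mr}\to P$, the two projections $q$ tend to $(P\omega P)^{-1}P\omega$ and to $P$. Thus $c(\omega,j)\in M^{-1}\Delta_bM$.

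Finally, $M$ is an invertible limit of the elements $D_n^{-1}Pg_n\gamma^mP$. These lie in $\cZ^\times E^\times$ by Proposition \ref{ring}(c). As $E$ is closed, $M$ normalizes it.
\end{proof}

\subsection{Corollaries}

The passage from automorphisms to translations in the next proof follows an idea of Katok and Spatzier \cite{KS}.

\begin{coro}\label{haar}
There is a measurable map $x\mapsto\fa(x)$ from $X$ to a finite set of closed $E$-submodules of $\fu$ such that, almost everywhere, $\tau(b,x)$ is the Haar measure of the group $\Exp\fa(x)$. Moreover $\fa(gx)=z(g)\fa(x)$ for $g\in\Gamma$.
\end{coro}

\begin{proof}
Fix a typical $b$, and put $c=Mc_0^{-1}M^{-1}$. This automorphism contracts $U$, and it does not depend on $x$. Let $D$ be the closed group of all $u\in U$ with $\tau(b,x)u=\tau(b,x)$, up to scalars as always. It is preserved by $c$.

For almost every $x$, and $\tau(b,x)$-almost every $u$, the point $u(b,x)$ is again typical. So by Fact \ref{leafwise}(a), $c$ fixes both $\tau(b,x)$ and $\tau(b,x)u^{-1}$. This means that $c(u)^{-1}u\in D$. Applying powers of $c$ and multiplying, we get $c^n(u)^{-1}u\in D$ for all $n$. In the limit $u\in D$. Thus $\tau(b,x)$ is carried by $D$.

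Since $U$ is a torsion group, the scalars by which $D$ acts are trivial, and $D$ is unimodular. So $\tau(b,x)$ is the Haar measure of $D$. By Theorem \ref{lazard}, $\fa(b,x)=\Log D$ is a closed additive group. It is preserved by every $Mc(\omega,j)^{\pm1}M^{-1}$, so it is a module over $MEM^{-1}=E$.

By \eqref{equiv} and Corollary \ref{inR} we have $\fa(fb,fx)=z(f)\fa(b,x)$ for $f\in F$. Apply Theorem \ref{kakutani} to $\Omega=X\times z(\Gamma)$ and the function $(b,x,\zeta)\mapsto\zeta^{-1}\fa(b,x)$. It shows that $\fa(b,x)$ is an equivariant function of $x$ alone. By ergodicity its values lie in one orbit of the finite group $z(\Gamma)$.
\end{proof}

Fix one value $\fa$ of this map. Let $\nu_\fa$ be the normalized restriction of $\nu$ to $X_\fa=\{x:\fa(x)=\fa\}$, and let $S$ be the stabilizer of $\nu_\fa$ in $\GL_N(k)$. Then $\nu$ is the average of the finite orbit $\Gamma\nu_\fa$. The measure $\nu_\fa$ is ergodic under the stabilizer of $\fa$ in $\Gamma$, which lies in $S$.

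By Fact \ref{leafwise}(a), the set $B\times X_\fa$ is $U$-invariant up to a null set. Fact \ref{leafwise}(b) and (c) then give
\begin{equation}\label{inS}
\Exp(\iota_b\fa)\subseteq S
\end{equation}
for almost every $b$. By continuity this holds for every $b$.

\begin{coro}\label{centre}
For almost every $b$ there is a $\nu_\fa$-conull set $X_b$ with the following property. If $u\in1+V_0+\fu_b$, $\|u-1\|<1$ and $x,ux\in X_b$, then $u\in S$.
\end{coro}

\begin{proof}
Put $g_n=b_1\cdots b_n$. For almost every $b$ there is a $\nu_\fa$-conull set $X'$ with two properties. First, if $x,wx\in X'$ and $w\in1+\fu_b$, then $w\in S$. This follows from Fact \ref{leafwise}(a) and \eqref{inS}. Second, for $x\in X'$ the points $g_n^{-1}x$, taken over those $n$ with $z(g_n)\fa=\fa$, equidistribute to $\nu_\fa$. This follows from Theorem \ref{kakutani} and Birkhoff's theorem.

Let $C$ be the compact group $\{1+v\in S:v\in V_0,\ \|v\|<1\}$. Let $X_b$ consist of those $x\in X'$ with $c'x\in X'$ for Haar almost every $c'\in C$. It is conull.

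Write $u=cw$, where $c=1+(u-1)_0$ and $w\in1+\fu_b$. Then $c$ commutes with $\Gamma$, and $g_n^{-1}wg_n\to1$. Comparing the equidistribution of $x$ and of $ux$ gives $c\nu_\fa=\nu_\fa$. Thus $c\in C$. Choose $c'\in C$ such that $c'x$ and $c'c^{-1}ux$ both lie in $X'$. These points differ by $c'wc'^{-1}\in1+\fu_b$. Therefore $w\in S$.
\end{proof}

\section{Main results}\label{mainsec}

\subsection{From nearby points to leaves and back}

Given $b\in B$, put $g_n=b_1\cdots b_n$ and define norms on $V$ by
\[
\|v\|_n=\max_{i\ge0}\ \rho_i(g_n)\,\|g_n^{-1}(v_i)\| .
\]
They satisfy $\|v\|_n\le\|v\|_{n+1}\le C\|v\|_n$ for a constant $C$. If $V_iV_j$ has a non-zero component in $V_l$, comparison of spectral radii gives $\rho_l\le\rho_i\rho_j$. So these norms are submultiplicative. For $0<\eps<1$ we therefore get a decreasing sequence of compact open subgroups
\[
K_n=\{1+v:\|v\|_n\le\eps\}.
\]
By \eqref{align}, their intersection $K_\infty$ lies in $1+V_0+\fu_b$. Put $S_n=S\cap K_n$.

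The next proof moves a pair of points backward along one word and forward along another. This device, and the use of a reverse martingale to control it, come from the exponential drift of Benoist and Quint \cite{BQ1,BQ2}. Here the second word is a permutation of the first, so the two have exactly the same norms.

\begin{prop}\label{drift}
There are $b\in B$ satisfying Corollary \ref{centre} and a compact set $Y$ with $\nu_\fa(Y)>0$ such that the following holds for every $0<\eps<1$. There is a neighbourhood $O$ of $1$ for which
\[
x,ux\in Y,\quad u\in O\cap K_n\qquad\Longrightarrow\qquad u\in K_{n+1}S_n\qquad(n\ge0).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $b$ and $Y$.} For $\pi\in\Sym(n)$, let $b^\pi$ be $b$ with its first $n$ letters permuted by $\pi$. Let $g_n^\pi$ be the product of these permuted letters, and put $k_\pi=g_n^\pi g_n^{-1}\in[\Gamma,\Gamma]$. The maps $(b,x)\mapsto(b^\pi,k_\pi x)$ define measure preserving actions of the groups $\Sym(n)$, compatible as $n$ grows.

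Let $h_1,\dots,h_s$ be the words of Lemma \ref{words}(d). Choose $0<\eta<\nu(X_\fa)$ such that $2\eta<|F|^{-\ell}$, where $\ell$ is their maximal length. Choose a compact set $\cK\subseteq B\times X$ of measure greater than $1-\eta^2$, on which Fact \ref{leafwise}(a) and Corollary \ref{haar} hold and $\fa(x)$ is continuous. By the maximal inequality for reverse martingales, outside a set of measure $\eta$ we have
\begin{equation}\label{doob}
\#\{\pi\in\Sym(n):(b^\pi,k_\pi x)\notin\cK\}\le\eta\,n!\qquad\text{for every }n.
\end{equation}
So we can fix $b$ satisfying Corollary \ref{centre}, in which every letter has frequency $1/|F|$, and a compact set $Y$ of positive measure on which \eqref{doob} holds and $[\Gamma,\Gamma]Y\subseteq X_\fa$.

Suppose that no neighbourhood $O$ works. Then there are $x_r,u_rx_r\in Y$ with
\begin{equation}\label{bad}
u_r\to1,\qquad u_r\in K_{n_r}\setminus K_{n_r+1}S_{n_r}.
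\end{equation}
Necessarily $n_r\to\infty$. We pass to subsequences freely.

\emph{Step 2: a limit algebra.} Choose $D_r\in\cZ^\times$ whose modulus on each $V_i$ is $\rho_i(g_{n_r})$ up to a bounded factor. Extend it by $1$ on $V_0$, and put $\Theta_r=D_rg_{n_r}^{-1}$. Then $\|\Theta_rv\|$ and $\|v\|_{n_r}$ are comparable, uniformly in $r$. So the associative products
\[
\Theta_r(\Theta_r^{-1}v\cdot\Theta_r^{-1}w)=D_r(D_r^{-1}v\cdot D_r^{-1}w)
\]
are uniformly bounded. We may assume that they converge to a product $v*w$. As $\rho_i(g_{n_r})\to\infty$ for $i\ge1$, we have $V'*V'\subseteq V'$.

Every $*$-product of $N$ elements of $V'$ vanishes. Indeed, suppose that $V_{i_1}\cdots V_{i_N}$ has a non-zero component in $V_l$, where all indices are positive. The ratio $\rho_l/(\rho_{i_1}\cdots\rho_{i_N})$ is at most $1$ on every letter. It is less than $1$ on the letter $\gamma^{2m}$, since otherwise $\fu_l$ would be spanned by components of $\fu_{i_1}\cdots\fu_{i_N}=0$. So the ratio tends to $0$ on $g_{n_r}$, as required.

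Thus Theorem \ref{lazard} applies to $(V',*)$. Write $\Log_*$ and $\Exp_*$ for its logarithm and exponential. By \eqref{bad} we may assume $\Theta_r(u_r-1)\to v$, and then $v\in V'$. It follows that
\[
\Theta_r\Log u_r\to\lambda:=\Log_*(1+v).
\]

Let $\fs$ be the $R$-submodule of $V'$ generated by $\fa$. Since $\fa$ is an $E$-module, $P\fs=\fa$. By Corollary \ref{inR}, each $\fs_r=\Theta_r\fs$ is an $R$-submodule. Hence so is
\[
\fs_\infty=\{w\in V':\dist(w,\fs_r)\to0\}.
\]

\emph{Step 3: $\lambda\in\fs_\infty$.} Call $\pi\in\Sym(n_r)$ \emph{good} if both $(b^\pi,k_\pi x_r)$ and $(b^\pi,k_\pi u_rx_r)$ lie in $\cK$. By \eqref{doob}, the proportion of other permutations is at most $2\eta$. By the choice of $b$ and $\eta$, for large $r$ a greater proportion of the words $g_{n_r}^\pi$ end in $h_l$. So for each $l$ we can choose good permutations $\pi=\pi_r$ for which $g_{n_r}^\pi$ ends in $h_l$.

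The words $g_{n_r}^\pi$ and $g_{n_r}$ have the same $\rho_i$. Hence $\|k_\pi(u_r-1)\|\le\eps$. By \eqref{align}, and because $u_r\to1$, the distance from this vector to $\fu_{b^\pi}$ tends to $0$. In the limit we obtain two points $(b',x')$ and $(b',u'x')$ of $\cK$, with $\fa(x')=\fa$ and $u'=\lim k_\pi u_rk_\pi^{-1}\in1+\fu_{b'}$. By Fact \ref{leafwise}(a), $u'\in\Exp(\iota_{b'}\fa)$. Therefore
\begin{equation}\label{near}
\dist\big(Pk_\pi(\Log u_r),\fa\big)\to0 .
\end{equation}
Now factor
\[
Pk_\pi=\big(D_r^{-1}Pg_{n_r}^\pi P\big)\,Q_{g_{n_r}^\pi}\,\Theta_r .
\]
The first factor has a bounded inverse on $\fu$. Since $k_\pi\in R^\times$, we have $\fa=Pk_\pi(\fs)$. So this inverse maps $\fa$ onto $Q_{g_{n_r}^\pi}\fs_r\subseteq\fs_r$. Let $Q_l\in R$ be a limit of the $Q_{g_{n_r}^\pi}$. Then \eqref{near} gives $Q_l\lambda\in\fs_\infty$.

The left ideal $\sum_lRQ_l$ equals $Re$ for an idempotent $e$. Every $Q_l$ kills $(1-e)V'$, so $e=1$ by Lemma \ref{words}(d). Thus $\lambda\in\sum_lRQ_l\lambda\subseteq\fs_\infty$.

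\emph{Step 4: returning to $S$.} Put
\[
T=\{w\in V':\ \Theta_r(s_r-1)\to w\text{ for some sequence }s_r\in S\}.
\]
The set $1+T$ is closed under $*$, so it is a subgroup of the torsion group $(1+V',*)$. By Theorem \ref{lazard}, $\Log_*(1+T)$ is an additive group.

Let $b'\in B$ and $w\in\fs_\infty\cap\fu_{b'}$. Using the projection $\iota_{b'}P\in R$, we find $w_r\in\fs_r\cap\fu_{b'}$ with $w_r\to w$. Then
\[
\Theta_r^{-1}w_r\in\fs\cap\fu_{g_{n_r}b'}\subseteq\iota_{g_{n_r}b'}\,\fa .
\]
So $\Exp(\Theta_r^{-1}w_r)\in S$ by \eqref{inS}, and in the limit $\Exp_*w\in1+T$. By the last assertion of Corollary \ref{inR}, every element of $\fs_\infty$ is a sum of such vectors $w$. Hence $\lambda\in\Log_*(1+T)$, that is, $v\in T$.

This means that $\|u_r-s_r\|_{n_r}\to0$ for some $s_r\in S$. For large $r$ we get $s_r\in S_{n_r}$ and
\[
\|u_rs_r^{-1}-1\|_{n_r+1}\le C\|u_r-s_r\|_{n_r}\le\eps .
\]
This contradicts \eqref{bad}.
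\end{proof}

\subsection{Conclusions}\label{conclusions}

\begin{thm}[Theorem \ref{intro-main} from the Introduction]\label{main}
Let $k$ be a local field of characteristic $p\ge2N-1$. Let $G\le\GL_N(k)$ be closed, let $\Lambda\le G$ be discrete, and let $\Gamma\le G$ and $\mu$ be admissible. Then every ergodic $\mu$-stationary probability measure $\nu$ on $G/\Lambda$ is $\Gamma$-invariant, and is the average of a finite $\Gamma$-orbit of homogeneous measures.
\end{thm}

\begin{proof}
By Proposition \ref{stiff}, $\nu$ is invariant, and so it is ergodic under $\Gamma$. It remains to prove that the measure $\nu_\fa$ of \S\ref{leaves} is homogeneous.

Take $b$ and $Y$ from Proposition \ref{drift}. Choose $\eps$ so small that $K_0$ acts freely on $K_0Y$. We may take $O$ to be an open subgroup of $K_0$. Shrink $Y$ so that it lies in one $O$-orbit and still has positive measure.

We first count orbits. If $x\in Y$, then by freeness every point of $Y\cap K_nx$ is $ux$ with $u\in O\cap K_n$. So $Y\cap K_nx\subseteq K_{n+1}S_nx$, which is a union of at most $[S_n:S_{n+1}]$ orbits of $K_{n+1}$. By induction, $Y$ meets at most $[S_0:S_n]$ orbits of $K_n$. Consequently, for each $n$, on at least half of the measure of $Y$ we have
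\begin{equation}\label{mass}
[S_0:S_n]\,\nu_\fa(K_nx)\ge\tfrac12\nu_\fa(Y).
\end{equation}

For $y\in S_0K_nx$, the set $\{s\in S_0:sy\in K_nx\}$ is a single coset of $S_n$. Averaging over the compact group $S_0$ therefore gives, for every $S_0$-invariant Borel set $Z$,
\begin{equation}\label{plaque}
[S_0:S_n]\,\nu_\fa(Z\cap K_nx)=\nu_\fa(Z\cap S_0K_nx).
\end{equation}
The compact sets $S_0K_nx$ decrease to $S_0K_\infty x$. By \eqref{mass}, we get $\nu_\fa(S_0K_\infty x)>0$ for all $x$ in a set of positive measure.

Let $\nu_x$ be the conditional measure of $\nu_\fa$ on $K_\infty x$. By Corollary \ref{centre} it is carried by $S_0x$, for almost every $x$. So for almost every $x$ in our set, martingale convergence and \eqref{plaque} give
\[
\mathbf 1_Z(x)=\nu_x(Z)=\lim_n\frac{\nu_\fa(Z\cap K_nx)}{\nu_\fa(K_nx)}
=\frac{\nu_\fa(Z\cap S_0K_\infty x)}{\nu_\fa(S_0K_\infty x)}.
\]
Let $Z$ run over a countable family which separates the $S_0$-orbits. We conclude that $\nu_\fa(S_0x)=\nu_\fa(S_0K_\infty x)>0$ for some $x$. By ergodicity, $\nu_\fa(Sx)=1$.

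Finally, the orbit $Sx$ is closed. Indeed, every point of $X$ has a neighbourhood which is a free orbit of a compact open subgroup $K$. Inside it, all the $(S\cap K)$-orbits contained in $Sx$ have the same positive measure. So there are finitely many of them, and each is compact.
\end{proof}

\begin{coro}[Corollary \ref{intro-tori} from the Introduction]\label{tori}
Let $q$ be a power of $p\ge2d+1$, and let $\Gamma\le\SL_d(\F_q[t^{-1}])$ and $\mu$ be admissible. Then every ergodic $\mu$-stationary probability measure on $\big(\F_q((t))/\F_q[t^{-1}]\big)^d$ is a finite average of Haar measures on cosets of closed subgroups.
\end{coro}

\begin{proof}
Put $k=\F_q((t))$ and $N=d+1$. The torus is $G/\Lambda$, where
\[
G=\SL_d(\F_q[t^{-1}])\ltimes k^d,\qquad\Lambda=\SL_d(\F_q[t^{-1}])\ltimes\F_q[t^{-1}]^d .
\]
Let $Sx$ carry one of the homogeneous measures given by Theorem \ref{main}. The group $S\cap k^d$ is open and normal in $S$. Its orbits in $Sx$ are open and have equal measure. So there are finitely many, and each is a coset of a closed subgroup of the torus, carrying its Haar measure.
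\end{proof}

\section{Further questions}\label{questions}

\subsection{Small characteristic}

Our proof needs only that $p\ge N$ and that $\mathrm M_N$ is a semisimple $\bH$-module. Without semisimplicity, Lemma \ref{words}(d) and the last assertion of Corollary \ref{inR} have no evident analogue. For invariance under a full semisimple group no restriction on $p$ is needed \cite{MS}.

\begin{quest}
Does Theorem \ref{main} hold in every positive characteristic?
\end{quest}

\subsection{Orbit closures}

In characteristic zero, Benoist and Quint \cite{BQ3} went on to classify orbit closures. Their argument uses recurrence away from homogeneous subsets, and a countability statement for such subsets. We have proved neither here.

\begin{quest}
In Theorem \ref{main}, suppose that $G$ is algebraic and $\Lambda$ has finite covolume. Is every $\Gamma$-orbit closure a finite union of closed orbits of finite volume?
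\end{quest}

\end{document}
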